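# Log-Concavity of Poisson Shrinkage Priors and Polynomial-Time Inference in Generalized Additive Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a prior that shrinks a function towards a parametric subspace by giving each remaining block of basis coefficients a variance proportional to a Poisson count. The prior has exact zeros and is far from log-concave. We show that, for every design, adding Gaussian noise to the signal makes its density log-concave on a very large ball, up to a negligible factor. Consequently the posterior can be sampled in polynomial time under log-concave likelihoods for the noisy signal, including probit, ordinal, rank and random-effects likelihoods. A deconvolution argument adds logistic regression. These results require no eigenvalue, sparsity or signal-strength condition. In sparse additive models for binary data, the same posterior adapts to unknown sparsity and smoothness at a near-minimax rate, and it reduces to the parametric posterior when the truth lies in the subspace. Proofs are given in the supplementary material.

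## 1 Introduction

Shrinkage can be carried out by minimizing a penalized likelihood or by computing a posterior distribution. For ridge-type shrinkage both tasks are easy. For sparse shrinkage they differ. The lasso and its extensions to additive models (Ravikumar et al., 2009; Meier et al., 2009) are convex programs for every design and every log-concave likelihood. The matching log-concave prior, the Laplace prior, gives a posterior that fails to contract at the sparse rate (Castillo et al., 2015). Spike-and-slab and horseshoe priors have good statistical properties, but their posteriors can be multimodal.

Shin, Bhattacharya and Johnson (2016) extended the horseshoe so that it shrinks a function towards a subspace. They argued that their prior is computationally preferable to discrete model search, and applied it to high-dimensional additive models and to a non-Gaussian likelihood. Their theory covers one covariate, Gaussian errors and known smoothness, and gives no bound on running time. The larger question is whether a statistically accurate shrinkage prior can be used as freely as a convex penalty. That would mean polynomial-time inference for any design, any data and a wide class of likelihoods. We show that it can, at the cost of logarithmic factors in the rate.

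To describe the result, write the vector of function values as

$$F=\Phi\beta=\Phi_0\beta_0+\sum_{j=1}^p\Phi_j\beta_j\in\mathbb R^n. \tag{1}$$

The columns of $\Phi_0$ span the null subspace, and $\Phi_1,\dots,\Phi_p$ are blocks of basis functions. Suppose that the data $Y$ depend on $F$ through a latent vector,

$$Z=F+\varepsilon,\qquad \varepsilon\sim\mathrm N(0,I_n),\qquad p(Y\mid Z)\propto e^{-W(Z)}, \tag{2}$$

where $W$ is convex. Probit regression is the standard example (Albert and Chib, 1993). If $m$ is the prior density of $Z$, the posterior density of $Z$ is proportional to $e^{-W}m$. Our main theorem gives a sparse prior for which $m$ is essentially log-concave, whatever the design. One property of the prior then serves all likelihoods of the form (2).

The sampling guarantees that we know for sparse posteriors concern Gaussian responses and restrict the design or the signal. Yang et al. (2016) prove rapid mixing under design conditions and a gap condition on the coefficients. Montanari and Wu (2024) treat random designs with $n\gtrsim p$. Kumar et al. (2026) sample the spike-and-slab posterior for independent Gaussian designs with about $s^{3/2}$ observations, where $s$ is the sparsity. Those papers study established priors, whereas we choose the prior to suit the problem. Closest in spirit is McDonald and Barron (2024), who prove log-concavity of an auxiliary marginal for a neural network posterior. They were unable to combine it with risk control. For non-Gaussian responses, contraction rates are known (Jiang, 2007; Bai, 2020), but without sampling guarantees.

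Several ingredients are borrowed. Compound Poisson shrinkage priors appear in Polson and Scott (2012) and Zhang and Li (2015). Brascamp and Lieb (1976) derived log-concavity of a marginal from a variance inequality, and we follow that route with Poisson counts as the integrated variables. The variance inequality comes from the Bochner identity for birth-and-death chains (Boudou et al., 2006; Kondratiev et al., 2013; Göbel et al., 2026). Those papers discard a sum of squares in the identity. We keep it, and use it to absorb the non-convex part of the interaction between counts. This is the step that removes all conditions on the design.

## 2 Preliminaries

We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm and $\|x\|_H^2=x^THx$. For $N\in\{0,1,\dots\}^p$, let $|N|=\sum_jN_j$ and $N!=\prod_jN_j!$. The $\mathrm N(0,\tau^2)$ density is $\varphi_\tau$. Constants implicit in $\lesssim$ and $O(\cdot)$ are absolute unless stated otherwise. Running times count arithmetic operations, standard random variates and evaluations of $W$.

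The block $\Phi_j$ has $k_j\ge1$ columns, each of norm at most one. This normalization is the only restriction on the design.

## 3 The Poisson shrinkage prior

Fix $g\ge1$ and numbers $D,L$ with

$$D\ge\max\Big\{100,\ n+gk_0,\ \sum_{j=0}^pk_j\Big\},\qquad 20\log D\le L\le D .$$

One should think of $D$ as polynomial in the size of the problem and of $L$ as a multiple of $\log D$. For a sufficiently small absolute constant $c_0\le 1/5$, put

$$\lambda_j^2=c_0^{-1}\big(Lk_j+L^3\|\Phi_j\|^2\big),\qquad j=0,\dots,p .$$

The prior $\Pi$ takes $\beta_0\sim\mathrm N(0,gI)$ and, independently for $j=1,\dots,p$,

$$N_j\sim\mathrm{Poisson}(e^{-L}),\qquad \beta_j\mid N_j\sim\mathrm N\big(0,\ N_jL\lambda_j^{-2}I\big). \tag{3}$$

A block with $N_j=0$ vanishes, and $N=0$ places $F$ in the null subspace. Minimizing $\lambda_j^2|\beta_j|^2/(2LN_j)+LN_j$ over $N_j$ gives roughly $\sqrt2\lambda_j|\beta_j|$, so the prior resembles the group lasso. Unlike the Laplace prior, it charges at least $L$ for every nonzero block.

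**Theorem 3.1** (log-concavity). *Let $m$ be the density of $F+\varepsilon$ under (3). For every design there is a log-concave function $\tilde m$ on $\mathbb B=\{z:|z|\le D^3\}$ such that*

$$(1-D^{-13})\,\tilde m\le m\le\tilde m\quad\text{on }\mathbb B .$$

Theorem 3.1 is a discrete analogue of Prékopa's theorem. The density $m$ is a mixture over all $2^p$ patterns of zero blocks, and the blocks may be arbitrarily collinear. Log-concavity is possible because a block enters the model through many small increments of variance.

### 3.1 Posterior computation

The likelihood in (2) is $\mathcal L(F)=\mathbb E\,e^{-W(F+\varepsilon)}$. We impose the following normalization.

**(A)** $W:\mathbb R^n\to[0,\infty]$ is closed and convex, and $W\le D$ on the ball of radius $1/D$ about a known point $z_0$ with $|z_0|\le D-1$.

**Theorem 3.2** (sampling). *Assume (A), and let $e^{-D}\le\delta\le1/2$. For every design, a draw within total variation distance $\delta$ of the posterior of $(N,\beta)$ can be produced in expected time polynomial in $D$. The same holds for any likelihood within a factor two of a known multiple of $\mathcal L$, given evaluations of its ratio to $\mathcal L$.*

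The target is the ordinary posterior under (3), without tempering. The model need not be correct and no warm start is needed.

The next lemma brings in likelihoods that have no latent Gaussian representation.

**Lemma 3.3** (deconvolution). *Let $v:\mathbb R\to[0,\infty)$ extend analytically to a neighborhood of the strip $\{x+is:|s|\le1\}$. Suppose that $|v'(x+is)|\le A$ and $|v'''(x+is)|\le Av''(x)$ on the strip. For $\tau\le\tau_0(A)$, the function*

$$\ell_\tau(x)=\int_{-1}^1e^{-v(x+is)}\varphi_\tau(s)\,ds$$

*is log-concave, satisfies $\frac12e^{-v}\le\ell_\tau\le2e^{-v}$, and obeys*

$$\sup_x\big|e^{v(x)}(\ell_\tau*\varphi_\tau)(x)-1\big|\le C(A)\,e^{-1/(4\tau^2)} .$$

### 3.2 Posterior concentration rate

We now show that the prior retains the accuracy of the group lasso. Let the likelihood be $e^{-V}$, where $V(F)=\sum_iv_i(F_i)$. Assume that the $v_i$ are nonnegative and twice continuously differentiable, with $0\le v_i''\le1$ and $V(0)\le D$. Write

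$$B(F,F')=V(F)-V(F')-\nabla V(F')^T(F-F').$$

Fix a target $F^*$, a set $S\subset\{0,\dots,p\}$ containing $0$, and an approximation $F^\circ=\Phi\beta^*$ with $\beta^*_j=0$ for $j\notin S$. Put $\xi=-\nabla V(F^*)$, $\Lambda=\sum_{j\in S}\lambda_j^2$ and $\|b\|_\lambda=\sum_j\lambda_j|b_j|$. For $\gamma,\phi\in(0,1]$ and $h\in(0,\infty]$, define

$$\varrho=B(F^\circ,F^*)+\gamma|F^\circ-F^*|^2+\frac{\Lambda}{\gamma\phi^2},$$

and consider the following conditions.

- **(C1)** $v_i''\ge\gamma$ on $[F_i^*-2h,F_i^*+2h]$ for all $i$.
- **(C2)** $|\Phi_j^T\xi|\le\lambda_j/5$ for all $j\ge0$.
- **(C3)** $\phi^2\|b_S\|_\lambda^2\le\Lambda|\Phi b|^2$ whenever $\|b_{S^c}\|_\lambda\le8\|b_S\|_\lambda$.
- **(C4)** $|\beta_0^*|^2\le g\lambda_0^2$, $\max_j\lambda_j|\beta_j^*|\le D^{10}$, $\|F^\circ-F^*\|_\infty\le h/2$, and every row of every $\Phi_j$ has norm at most $\lambda_jh/(250\varrho)$.

**Theorem 3.4** (oracle inequality). *Under (C1)–(C4), for an absolute constant $C$,*

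$$\Pi\Big(\sum_{i=1}^n\min\{(F_i-F_i^*)^2,h^2\}>C\varrho/\gamma\ \Big|\ Y\Big)\le4e^{-L}.$$

Condition (C3) is the compatibility condition of lasso theory (Bühlmann and van de Geer, 2011). For $s$ single coefficients and a fixed null subspace, $\Lambda\asymp(1+s)L^3$. None of (C1)–(C4) is needed for computation.

## 4 Examples of likelihoods

In each example the predictor is measured in units of a known latent scale.

(i) *Probit and ordinal regression.* Here $W$ is zero on a product of intervals and infinite elsewhere. For binary data, take $z_0=2Y-1$. Interval-censored responses are handled in the same way.

(ii) *Unknown monotone transformation.* The rank likelihood has $W=0$ on the cone $\{z:z_i\le z_k\text{ whenever }Y_i<Y_k\}$ and $W=\infty$ elsewhere. Condition (A) holds with $z_0$ equal to the ranks divided by $n$, provided $D\ge2n$.

(iii) *Observation-level random effects.* Any log-concave likelihood with an independent Gaussian effect added to each predictor has the form (2). Examples are Poisson–lognormal regression, the Cox partial likelihood with lognormal frailties, and log-spline density estimation on a grid with a random effect in each cell. For count data, $D$ must exceed a polynomial in the total count.

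(iv) *Logistic regression.* The functions $v(x)=\log(1+e^{\pm x})$ satisfy Lemma 3.3 with an absolute constant $A$. Take $\tau=c/\sqrt{\log D}$ for a small absolute constant $c$, and let the predictor be $\tau F$. Set

$$W(z)=-\sum_i\log\{\ell_{\tau,i}(\tau z_i)/2\},$$

where $\ell_{\tau,i}$ corresponds to the $i$th response. Condition (A) holds with $z_0=0$ once $D$ exceeds a constant multiple of $n$. By the lemma, the logistic likelihood is within a factor two of $2^n\mathcal L$. Theorem 3.2 therefore applies to the logistic posterior itself. The required evaluations are integrals of analytic functions in one or two dimensions.

## 5 Additive models

Let $(x_i,Y_i)$ be independent and identically distributed, with $P(Y_i=1\mid x_i)=G(f_0(x_i))$. The link $G$ is the normal or the logistic distribution function. Suppose that

$$f_0=\sum_{l=1}^{k_0}\theta_{0l}\psi_{0l}+\sum_{j\in J}\sum_{l\ge1}\theta_{jl}\psi_{jl},\qquad J\subset\{1,\dots,d\},$$

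where $k_0$ is fixed and all basis functions are bounded by one. In an additive model, $\psi_{jl}$ depends only on the $j$th covariate. Varying coefficient models have the same form. For fixed constants $c_1\in(0,1]$, $C_1$ and $\alpha_0>1/2$, we use two conditions.

- **(B1)** The population Gram matrix of any finite set of basis functions has eigenvalues in $[c_1,1/c_1]$.
- **(B2)** $\|f_0\|_\infty\le C_1$, $|\theta_0|\le C_1$, and $\sum_ll^{2\alpha_j}\theta_{jl}^2\le C_1$ with $\alpha_j\ge\alpha_0$ for each $j\in J$.

Take $D=(nd)^2$ and $L=(20+k_0)\log D$. Let $\tau=1$ for the probit link, let $\tau$ be as in example (iv) for the logistic link, and put $g=n/\tau^2$. The columns of $\Phi$ are $n^{-1/2}\{\psi_{jl}(x_i)\}_{i\le n}$ for $l\le n$. For each $j\ge1$, form blocks by cutting the index $l$ at $\lceil L^2\rceil2^a$, $a=0,1,\dots$. The predictor is $f(x_i)=\tau F_i$. The prior does not use $J$ or the $\alpha_j$.

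With $L_\tau=L/\tau^2$, define

$$\epsilon_n^2=\sum_{j\in J}\Big(\frac{L_\tau}{n}\Big)^{2\alpha_j/(2\alpha_j+1)}+\frac{(1+|J|)L_\tau L^2}{n}.$$

**Theorem 5.1.**

*(a) For all large $n$ and all data sets, the posterior can be sampled to total variation error $e^{-nd}$ in expected time polynomial in $n$ and $d$.*

*(b) Assume (B1), (B2) and $\epsilon_n^2=o(n^{-1/2})$. For any $\zeta_n\to\infty$,*

$$\mathbb E_0\,\Pi\Big(\frac1n\sum_i\min\big[\{f(x_i)-f_0(x_i)\}^2,1\big]>\zeta_n\epsilon_n^2\ \Big|\ Y\Big)\to0 .$$

*(c) If in addition $J=\emptyset$, then $\mathbb E_0\,\Pi(N=0\mid Y)\to1$.*

The loss in (b) bounds the mean squared error of the success probabilities. Up to powers of $\log(nd)$, the rate agrees with the minimax rate of sparse additive regression (Raskutti et al., 2012), and it adapts to the smoothness of each component separately.

By (c), when the null model is true the posterior merges in total variation with the parametric posterior under the prior $\theta_0\sim\mathrm N(0,I)$. If instead $f_0$ stays a fixed distance from the null subspace in the loss of (b), then $\Pi(N=0\mid Y)\to0$ in probability. Thresholding this probability therefore selects consistently between the parametric and the nonparametric model.

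## 6 Conclusion

A prior can have exact zeros and near-minimax concentration, and still be log-concave at the scale of the noise. This gives a Bayesian counterpart of the group lasso whose posterior is computable for every design under a broad class of likelihoods.

The polynomial in Theorem 3.2 has high degree, so the theorem establishes tractability and does not supply a practical algorithm. The rates lose logarithmic factors. The prior has a lasso-like bias, and we make no claim about coverage of credible sets. Poisson regression and log-spline density estimation without random effects are not covered.

## Supplementary Material

### A. The interaction between two counts

Put $R=D^3$, $K_0=g\Phi_0\Phi_0^T$ and $K_j=L\lambda_j^{-2}\Phi_j\Phi_j^T$. Given $N$, the vector $Z$ is centered Gaussian with covariance $\Sigma_N=I+K_0+\sum_{j\ge1}N_jK_j$. For $j\ge1$,

$$\operatorname{tr}K_j\le c_0,\qquad\|K_j\|\le\kappa:=c_0/L^2 .$$

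Fix $z\in\mathbb B$. Define $q_j(v)=v^TK_jv/2$ and

$$\Psi(v)=e^{-2L}\sum_{k=1}^pe^{q_k(v)},\qquad G_N(v)=\tfrac12v^T\Sigma_Nv+\Psi(v)-z^Tv .$$

Let $u=u(N)$ minimize $G_N$, and put $\tilde U(N)=-\min G_N$. Without $\Psi$, this quantity would equal $U(N)=z^T\Sigma_N^{-1}z/2$. We have

$$m(z)=(2\pi)^{-n/2}\sum_N\Pi(N)\det(\Sigma_N)^{-1/2}e^{-U(N)} .$$

Define $\tilde m$ by replacing $U$ with $\tilde U$, and let $\mu=\mu_z$ be the distribution of $N$ proportional to the terms of $\tilde m$.

The term $\Psi$ keeps the $q_k(u)$ bounded. Indeed, $G_N(u)\le\Psi(0)\le1$ gives $\Psi(u)\le R^2$. Also $u^T\nabla G_N(u)=0$ gives $|u|^2\le z^Tu$. Hence, for all $N$,

$$-1\le\tilde U\le U\le R^2/2,\qquad|u|\le R,\qquad q_k(u)\le3L,\qquad|K_ku|^2\le\sigma^2:=6c_0/L. \tag{4}$$

**Local geometry.** At a given $N$, set

$$\eta_k=e^{q_k(u)-2L},\qquad J_k=K_k+K_kuu^TK_k,\qquad|x|_k^2=x^TJ_kx,$$

$$H=\nabla^2G_N(u)=\Sigma_N+\sum_k\eta_kJ_k,\qquad Q(a,b)=\sum_k\eta_k|a|_k^2|b|_k^2 .$$

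Then $\|J_k\|\le2\sigma^2$ and $\operatorname{tr}J_k\le2c_0$.

If $|v-u|\le2\sigma$, then

$$|q_k(v)-q_k(u)|\lesssim\sigma^2,\qquad|x^TK_k(v-u)|\le2\sigma\kappa^{1/2}(x^TK_kx)^{1/2}.$$

So $\eta_k$, $|\cdot|_k$ and $H$ change by bounded factors when $u$ is replaced by $v$. Differentiating $e^{q_k}$ shows that, on this ball,

$$|\nabla^3\Psi[a,b,x]|\lesssim\sum_k\eta_k|a|_k|b|_k|x|_k,\qquad|\nabla^4\Psi[a,a,b,b]|\lesssim Q(a,b). \tag{5}$$

Let $d_i(N)=u(N+e_i)-u(N)$. It satisfies

$$\nabla G_N(u+d_i)=-K_i(u+d_i), \tag{6}$$

and the right side has norm at most $\sigma$. Strong convexity gives $|d_i|\le\sigma$, and then $\|d_i\|_H^2\lesssim\sigma^2$. In particular, the local quantities at $N$ and at $N+e_i$ are comparable.

Define the birth rates and their ratios by

$$r_j(N)=(N_j+1)\frac{\mu(N+e_j)}{\mu(N)},\qquad\rho_{ij}(N)=\frac{r_i(N+e_j)}{r_i(N)} .$$

With $T_{ij}=\operatorname{tr}(\Sigma_N^{-1}K_i\Sigma_N^{-1}K_j)$, put

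$$\omega_{ij}(N)=Lq_j(d_i)+L^{-1}q_i(d_j)+Q(d_i,d_j)+T_{ij}.$$

**Lemma A.1.** *For all $i,j$ and all count vectors $N,M$:*

*(i) $\omega_{ij}\lesssim c_0$, $\ \frac12\le\rho_{ij}\le2$, and $|1-\rho_{ij}-d_i^THd_j|\lesssim(\omega_{ij}\omega_{ji})^{1/2}$.*

*(ii) $\sum_jM_j\,\omega_{ij}(M-e_j)\lesssim c_0$.*

*Proof of (i).* The bound on $\omega_{ij}$ follows from the estimates above. Write $a=d_i$ and $b=d_j$. We have $\rho_{ij}=e^{-\Delta}$, where $\Delta$ is the mixed second difference of $\tilde U+\frac12\log\det\Sigma_N$ in the directions $e_i,e_j$.

Consider first the determinant. Its contribution is

$$-\tfrac12\int_0^1\!\!\int_0^1T_{ij}(N+se_i+te_j)\,ds\,dt .$$

Here $T_{ij}$ is the squared Frobenius norm of $X_{ij}=K_i^{1/2}\Sigma^{-1}K_j^{1/2}$. Since $\partial_sX_{ij}=-X_{ii}X_{ij}$ and $\partial_tX_{ij}=-X_{ij}X_{jj}$, it changes by a bounded factor over the unit square. The contribution is therefore $O(T_{ij})$.

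Next, compare $u(N+e_i+e_j)$ with $u+a+b$, and call the difference $y$. By (6), the gradient of $G_{N+e_i+e_j}$ at $u+a+b$ is

$$\int_0^1\!\!\int_0^1\nabla^3\Psi(u+sa+tb)[a,b,\cdot\,]\,ds\,dt+K_ib+K_ja .$$

By (5) and Cauchy–Schwarz, its squared $H^{-1}$-norm is at most a constant times

$$E:=Q(a,b)+\kappa\{q_i(b)+q_j(a)\}.$$

Both points lie within $2\sigma$ of $u$, where the Hessian is comparable to $H$. Thus

$$\|y\|_H^2\lesssim E\lesssim\omega_{ij}, \tag{7}$$

and evaluating $G_{N+e_i+e_j}$ at $u+a+b$ overestimates its minimum by $O(E)$.

Let $\chi(s,t)=a^T\nabla^2G_N(u+sa+tb)\,b$. By (6),

$$b^TK_i(u+a)=-\int_0^1\chi(s,0)\,ds,\qquad a^TK_j(u+b)=-\int_0^1\chi(0,t)\,dt. \tag{8}$$

The second difference of $\tilde U$ is consequently

$$-\int_0^1\!\!\int_0^1\{\chi(s,t)-\chi(s,0)-\chi(0,t)\}\,ds\,dt-q_i(b)-q_j(a)+O(E).$$

By (5), the expression in braces is $-\chi(0,0)+O(Q(a,b))$. Therefore

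$$\Delta=a^THb+O\big(q_j(a)+q_i(b)+Q(a,b)+T_{ij}\big).$$

This gives $|\Delta|\lesssim c_0$, and hence the bounds on $\rho_{ij}$.

Finally, (5) gives $|\chi(0,t)-\chi(0,0)|\lesssim Q(a,b)^{1/2}\|b\|_H$, and similarly for $\chi(s,0)$. Combining this with (8) and (4),

$$(a^THb)^2\lesssim L\min\{q_j(a),q_i(b)\}+Q(a,b).$$

Each of $q_j(a)$, $q_i(b)$, $Q(a,b)$, $T_{ij}$ and $L\min\{q_j(a),q_i(b)\}$ is at most $(\omega_{ij}\omega_{ji})^{1/2}$. The claim follows from $1-\rho_{ij}=\Delta+O(\Delta^2)$.

*Proof of (ii).* Take all local quantities at $M$. Let $a'=d_i(M)$, and for $M_j\ge1$ let $b_j=u(M)-u(M-e_j)$.

We first bound $\mathcal D=\sum_jM_jb_jb_j^T$. We have $\nabla G_M(u-b_j)=K_j(u-b_j)$. A Taylor expansion at $u$, with (4) and (5), gives for every $x$

$$(x^THb_j)^2\lesssim Lq_j(x)+\|b_j\|_H^2\,Q(b_j,x).$$

Moreover,

$$\sum_jM_jq_j(x)\le\|x\|_H^2,\qquad\sum_jM_jQ(b_j,x)=\sum_k\eta_k|x|_k^2\operatorname{tr}(J_k\mathcal D)\le2c_0\|\mathcal D\|\,\|x\|_H^2. \tag{9}$$

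Hence $\mathcal D\preceq C(L+c_0\|\mathcal D\|)H^{-1}$. Since $H\succeq I$ and $c_0$ is small, $\|\mathcal D\|\lesssim L$.

Now apply the notation of part (i) at $N=M-e_j$. There $b=b_j$ and $a=a'-y$. By (7),

$$Lq_j(y)+Q(y,b_j)\lesssim(L\kappa+\sigma^4)\|y\|_H^2\lesssim c_0\,\omega_{ij}(M-e_j).$$

This term can be absorbed on the left, so

$$\omega_{ij}(M-e_j)\lesssim Lq_j(a')+L^{-1}q_i(b_j)+Q(a',b_j)+T_{ij}(M).$$

Multiply by $M_j$ and sum over $j$. By (9), the four sums are at most constant multiples of

$$L\|a'\|_H^2,\qquad L^{-1}\|\mathcal D\|\operatorname{tr}K_i,\qquad c_0\|\mathcal D\|\,\|a'\|_H^2,\qquad\operatorname{tr}K_i .$$

Each is $O(c_0)$. ∎

### B. Proof of Theorem 3.1

Expectations in this section are under $\mu$. Write $f_j(N)=f(N+e_j)-f(N)$, and let $f_{ij}$ denote the second difference. Consider the birth-and-death generator

$$\mathcal Af(N)=\sum_j\{r_j(N)f_j(N)-N_jf_j(N-e_j)\}.$$

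Detailed balance states that

$$\mathbb E\,r_j(N)h(N)=\mathbb E\,N_jh(N-e_j). \tag{10}$$

The difference $\tilde U(N)-\tilde U(N+e_j)$ lies between $q_j(u(N+e_j))$ and $q_j(u(N))$. The corresponding increment of $\log\det\Sigma_N$ lies in $[0,c_0]$. Hence

$$e^{q_j(u)-L-1}\le r_j\le e^{2L}. \tag{11}$$

By (4), $\mu(N)/\mu(0)\le e^{R^2/2+1}e^{-L|N|}/N!$, and so

$$\sum_Ne^{|N|}\mu(N)/\mu(0)\le e^{R^2}. \tag{12}$$

In particular $\mathbb E|N|\le R^2$, by Jensen's inequality.

**Step 1: the Bochner inequality.** Let $f$ have finite support. Direct calculation gives

$$(\mathcal Af)_i=-f_i+\sum_j\{r_j\rho_{ij}f_{ij}+r_j(\rho_{ij}-1)f_j-N_jf_{ij}(N-e_j)\}.$$

Insert this in $\mathbb E(\mathcal Af)^2=-\mathbb E\sum_ir_if_i(\mathcal Af)_i$, and apply (10) to the last term. This yields

$$\mathbb E(\mathcal Af)^2=I_1+I_2+\mathbb E\sum_{i,j}r_ir_j(1-\rho_{ij})f_if_j,$$

where

$$I_1=\mathbb E\sum_ir_if_i^2,\qquad I_2=\mathbb E\sum_{i,j}r_ir_j\rho_{ij}f_{ij}^2 .$$

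By Lemma A.1(i), the last sum differs from $\mathbb E\|\sum_ir_if_id_i\|_H^2$ by at most a constant times $\mathbb E\sum_{i,j}r_ir_j\omega_{ij}f_i^2$. Since $\rho_{ij}\ge1/2$,

$$r_i(N)f_i(N)^2\le4r_i(N+e_j)\{f_i(N+e_j)^2+f_{ij}(N)^2\}.$$

Using (10) and both parts of Lemma A.1,

$$\mathbb E\sum_{i,j}r_ir_j\omega_{ij}f_i^2\le4\,\mathbb E\sum_ir_if_i^2\sum_jN_j\omega_{ij}(N-e_j)+4(\sup\omega_{ij})I_2\lesssim c_0(I_1+I_2).$$

For small $c_0$ we conclude that

$$\mathbb E(\mathcal Af)^2\ge\tfrac12\,\mathbb E\sum_ir_if_i^2+\mathbb E\Big\|\sum_ir_if_id_i\Big\|_H^2. \tag{13}$$

**Step 2: two variance inequalities.** After conjugation by $\sqrt\mu$, the operator $-\mathcal A$ is multiplication by $|N|$ plus a symmetric perturbation. By (11), the perturbation has boundedly many entries in each row, of order $(1+|N|)^{1/2}$. It is therefore infinitesimally bounded relative to $|N|$.

By the Kato–Rellich theorem, $\mathcal A$ is essentially self-adjoint on finitely supported functions. Its kernel consists of the constants, by irreducibility. The functions $\mathcal Af$ are thus dense among mean-zero functions. For $h\in L^2(\mu)$ this gives

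$$\operatorname{Var}h=\sup_f\Big\{2\,\mathbb E\sum_ir_ih_if_i-\mathbb E(\mathcal Af)^2\Big\}.$$

The first term of (13) now gives the Poincaré inequality

$$\operatorname{Var}h\le2\,\mathbb E\sum_ir_ih_i^2. \tag{14}$$

Next take $h=x^Tu(N)$, so that $h_i=x^Td_i$. The second term of (13), together with $2x^Tw-\|w\|_H^2\le x^TH^{-1}x$, gives

$$\operatorname{Cov}(u)\preceq\mathbb E\,H^{-1}. \tag{15}$$

**Step 3: log-concavity.** As a function of $z$, $\tilde U$ has gradient $u$ and Hessian $H^{-1}$, both bounded uniformly in $N$. By (15),

$$-\nabla^2\log\tilde m=\mathbb E\,H^{-1}-\operatorname{Cov}(u)\succeq0 .$$

**Step 4: comparison with $m$.** The function $G_N-\Psi$ is 1-strongly convex and has gradient $-\nabla\Psi(u)$ at $u$. By (4), $|\nabla\Psi(u)|\le\Psi(u)$. Hence

$$0\le U-\tilde U\le\Psi(u)+\Psi(u)^2/2,$$

which implies $e^{\tilde U-U}\ge1-2\Psi(u)$. By (11), (10) and (12),

$$\mathbb E\,\Psi(u)\le e^{1-L}\,\mathbb E\sum_jr_j=e^{1-L}\,\mathbb E|N|\le eD^{-14}.$$

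Thus $m/\tilde m=\mathbb E\,e^{\tilde U-U}$ lies in $[1-D^{-13},1]$. ∎

### C. Proof of Theorem 3.2

Given $(Z,N)$, the vector $\beta$ is Gaussian and can be drawn directly. It suffices to sample $(Z,N)$.

**Step 1: restriction to $\mathbb B$.** Consider the event $N=0$ and the ball in (A). The ball has volume at least $(2/(D\sqrt n))^n$, and $I\preceq\Sigma_0\preceq DI$. Hence

$$\int_{\mathbb B}e^{-W}m\ge\exp(-1-D-D^2/2-3D\log D)\ge e^{-D^2}. \tag{16}$$

Under the prior, $\mathbb E\,e^{|N|}\le2$. On $\{|N|\le4D^2\}$ we have $\|\Sigma_N\|\le5D^2$. A chi-squared tail bound then gives $\Pi(Z\notin\mathbb B)\le3e^{-4D^2}$. Since $W\ge0$, the posterior probability of this event is at most $3e^{-3D^2}$.

**Step 2: a Lipschitz envelope.** Let

$$W_1(z)=\min_{z'}\{W(z')+D^{10}|z-z'|\}.$$

This function is convex and $D^{10}$-Lipschitz, and $W_1\le W$. We propose from

$$\tilde p(z,N)\propto e^{-W_1(z)}\tilde m(z)\mu_z(N),\qquad z\in\mathbb B,$$

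and accept with probability $\exp(W_1-W+\tilde U-U)$. An accepted draw follows the posterior restricted to $\mathbb B$. We show that the acceptance rate $\int_{\mathbb B}e^{-W}m\big/\int_{\mathbb B}e^{-W_1}\tilde m$ is bounded below.

Put $t=D^{-6}$ and $\bar z=(1-t)z+tz_0$. If $W_1(z)\le D^3$, the minimizer $z'$ above has $|z-z'|\le t/D$. Write

$$\bar z=(1-t)z'+t\{z_0+(1-t)(z-z')/t\}.$$

The point in braces lies in the ball of (A), so convexity gives $W(\bar z)\le W_1(z)+1$.

The map $z\mapsto\bar z$ sends $\mathbb B$ into itself and has Jacobian at least $1/2$. It changes $\log\tilde m$ by at most $2$, because $\log\tilde m$ is $R$-Lipschitz. The part of $\int_{\mathbb B}e^{-W_1}\tilde m$ where $W_1\le D^3$ is therefore at most $4e^3\int_{\mathbb B}e^{-W}m$. The remaining part is at most $2e^{-D^3}$, which is negligible by (16).

**Step 3: drawing from $\mu_z$.** Run the chain with generator $\mathcal A$ from $N=0$. By (14) and (12), it is within total variation distance $\delta'$ of $\mu_z$ at time $R^2+2\log(1/\delta')$.

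Reversibility bounds the law at any time $t$ by $\mu_z/\mu_z(0)$, so (12) gives $\mathbb E|N_t|\le R^2$. Deaths occur at rate $|N_t|$, and the number of births equals the number of deaths plus $|N_t|$. The expected number of jumps up to time $t$ is thus at most $(2t+1)R^2$.

**Step 4: drawing $z$.** The marginal $\nu\propto e^{-W_1}\tilde m$ on $\mathbb B$ is log-concave, by Theorem 3.1. From $z$, draw $N\sim\mu_z$ and propose $z'\sim\mathrm N(z,s^2I)$ with $s=D^{-11}$. Accept with probability

$$\tfrac12\min\{1,\ \tilde p(z',N)/\tilde p(z,N)\}.$$

This chain is lazy and reversible for $\nu$.

For each $N$, $\log\tilde p(\cdot,N)$ is $2D^{10}$-Lipschitz on $\mathbb B$. From any point of $\mathbb B$, with probability at least $1/3$ the proposal lies in $\mathbb B$ and moves by at most $D^{-10}$. Proposals from two points at distance at most $s/10$ differ by at most $1/20$ in total variation. The transition laws from two such points therefore share mass at least $c$, an absolute constant.

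We use two results of Lovász and Simonovits (1993).

- If two subsets of $\mathbb B$ are at distance $a$, the complement of their union has $\nu$-measure at least $a/R$ times the smaller of their measures.
- A lazy reversible chain with conductance $\psi$, started from a law bounded by $M\nu$, is within $M^{1/2}(1-\psi^2/2)^k$ of $\nu$ after $k$ steps.

For any partition of $\mathbb B$ into two sets, consider on each side the points that cross with probability less than $c/2$. These two groups are at least $s/10$ apart. The first result then gives $\psi\gtrsim s/R$. The uniform law on $\mathbb B$ has $\log M\le4RD^{10}$, so polynomially many steps suffice. One more draw from $\mu_z$ gives $(z,N)$.

**Step 5: accuracy.** Choose $\delta'$ to be a small multiple of $\delta$ divided by the number of calls to Step 3.

Evaluating $\tilde U$ or $W_1$ is a convex minimization. The truncated epigraph has a membership oracle and known inner and outer balls, by (4) or (A). The ellipsoid method gives additive error $\delta''$ in time polynomial in $D$ and $\log(1/\delta'')$ (Grötschel et al., 1988). Such errors multiply rates and acceptance probabilities by $1+O(\delta'')$. By coupling, their total effect is $O(\delta'')$ times the expected number of transitions.

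For a likelihood within a factor two of a multiple of $\mathcal L$, add one more rejection step. It accepts with probability at least $1/4$. ∎

### D. Proof of Lemma 3.3

Constants here depend on $A$. The function $\ell_\tau$ is real by symmetry. Since $|v(x+t+is)-v(x)|\le A(|t|+|s|)$, we have $\ell_\tau=e^{-v}\{1+O(\tau)\}$.

Let

$$\pi(ds)=e^{-v(x+is)}\varphi_\tau(s)\,ds/\ell_\tau(x).$$

This is a complex measure on $[-1,1]$ of mass one, with $|\pi|(ds)\lesssim\varphi_\tau(s)\,ds$. Put $a(s)=v'(x+is)-v'(x)$. Then

$$(\log\ell_\tau)''(x)=-\int v''(x+is)\,d\pi+\int a^2d\pi-\Big(\int a\,d\pi\Big)^2 .$$

Both $|v''(x+is)-v''(x)|$ and $|a(s)|$ are $O(|s|v''(x))$. Also $0\le v''(x)\le A$, the upper bound by Cauchy's estimate. Thus $(\log\ell_\tau)''=-v''\{1+O(\tau)\}\le0$.

Finally,

$$(\ell_\tau*\varphi_\tau)(x)=\iint_{|s|\le1}e^{-v(x+t+is)}\varphi_\tau(t)\varphi_\tau(s)\,dt\,ds .$$

By the mean value property, the unit disc contributes exactly $e^{-v(x)}(1-e^{-1/(2\tau^2)})$. Elsewhere $|e^{-v(x+t+is)}|\le e^{-v(x)+A(1+|t|)}$. By Cauchy–Schwarz, that region contributes $O(e^{-v(x)}e^{-1/(4\tau^2)})$. ∎

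### E. Proof of Theorem 3.4

**Step 1: conditioning on $N$.** Let $\hat\beta=\hat\beta(N)$ minimize

$$V(\Phi\beta)+\frac{|\beta_0|^2}{2g}+\sum_{j\ge1}\frac{\lambda_j^2|\beta_j|^2}{2LN_j},$$

with $\beta_j=0$ when $N_j=0$. Let $P(N)$ be the minimum and $\hat F=\Phi\hat\beta$. Expanding at $\hat\beta$ gives

$$\mathbb E(e^{-V(F)}\mid N)=e^{-P(N)}\,\mathbb E\,e^{-B(\hat F+X,\hat F)},\qquad X\sim\mathrm N(0,\Sigma_N-I).$$

Also $0\le B(\hat F+X,\hat F)\le|X|^2/2$. The posterior of $N$ is thus proportional to weights $w_N$ satisfying

$$\det(\Sigma_N)^{-1/2}\le w_N\,e^{L|N|+P(N)}N!\le1. \tag{17}$$

The same expansion gives

$$\mathbb E\big(e^{B(F,\hat F)}\mid N,Y\big)\le\det(\Sigma_N)^{1/2}. \tag{18}$$

If $N_j\le e^L-1$ for $j\in S\setminus\{0\}$, subadditivity of $K\mapsto\log\det(I+K)$ gives

$$\log\det\Sigma_N\le\Lambda+|N_{S^c}|. \tag{19}$$

Since $w_0\ge e^{-2D^2}$ and $P\ge0$, the posterior probability of $|N|>e^{L/2}$ is at most $e^{-L}$. We discard this event.

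**Step 2: a basic inequality.** Define

$$\pi_j(x,k)=\frac{\lambda_j^2x^2}{2Lk}+Lk+\log k!,$$

with $0/0=0$. For $j\in S\setminus\{0\}$, let $N_j^*$ minimize $\pi_j(|\beta_j^*|,k)$ over integers $0\le k\le e^L-1$. Set $N_j^*=0$ for $j\notin S$.

For $k\le e^{L/2}$ and any $\beta_j$,

$$\pi_j(|\beta_j^*|,N_j^*)\le\pi_j(|\beta_j|,k)+\tfrac52\lambda_j|\beta_j-\beta_j^*|+2L. \tag{20}$$

To see this, put $a=(|\beta_j^*|-|\beta_j|)_+$ and $l=\lceil\lambda_ja/L\rceil$. By (C4), $k+l\le e^L-1$. Use $k+l$ as a competitor, together with $(x+a)^2/(k+l)\le x^2/k+a^2/l$.

Define

$$A^*=V(F^\circ)+\sum_{j\in S\setminus\{0\}}\pi_j(|\beta_j^*|,N_j^*),$$

$$A(N)=V(\hat F)+\sum_{j\in S\setminus\{0\}}\pi_j(|\hat\beta_j|,N_j)+\sum_{j\notin S}\Big(\frac{\lambda_j^2|\hat\beta_j|^2}{2LN_j}+\frac{LN_j}2\Big).$$

By (17), (19) and (C4),

$$w_{N^*}\ge e^{-A^*-\Lambda},\qquad w_N\le e^{-A(N)}\prod_{j\notin S}e^{-LN_j/2}/N_j! .$$

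There are at most $e^{L|S|}\le e^\Lambda$ remaining values of $N_S$. The product sums to at most $2$ over $N_{S^c}$. Hence $A(N)\le A^*+3\Lambda$, except on a set of posterior probability at most $2e^{-\Lambda}\le2e^{-L}$.

Put $b=\hat\beta-\beta^*$. Apply (20), (C2) and the inequality $\lambda^2x^2/(2Lk)+Lk/4\ge\lambda x/\sqrt2$. This gives

$$B(F^\circ+\Phi b,F^*)+\tfrac12\|b_{S^c}\|_\lambda+\tfrac L4|N_{S^c}|\le B(F^\circ,F^*)+3\|b_S\|_\lambda+5\Lambda. \tag{21}$$

**Step 3: localization.** We use the convexity argument of Bühlmann and van de Geer (2011). With the term in $N$ dropped, (21) also holds for $b'=tb$, $0\le t\le1$. As long as $\|\Phi b'\|_\infty\le h/2$, (C1) gives

$$\tfrac\gamma4|\Phi b'|^2+\tfrac12\|b'_{S^c}\|_\lambda\le3\|b'_S\|_\lambda+5\varrho .$$

Either $\|b'_S\|_\lambda\le5\varrho$, or (C3) applies and gives $\|b'_S\|_\lambda\le16\varrho$. In both cases $\|b'\|_\lambda\le122\varrho$. By (C4), $\|\Phi b'\|_\infty<h/2$ strictly, so by continuity the bounds hold at $t=1$. Returning to (21),

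$$\gamma|\hat F-F^*|^2+L|N_{S^c}|\lesssim\varrho,\qquad\|\hat F-F^*\|_\infty\le h .$$

By (18), (19) and Markov's inequality, $B(F,\hat F)\lesssim\varrho$ with conditional probability at least $1-e^{-L}$. By (C1),

$$B(F,\hat F)\ge\tfrac\gamma2\sum_i\min\{(F_i-\hat F_i)^2,h^2\}.$$

The triangle inequality completes the proof. ∎

### F. Proof of Theorem 5.1

Part (a) follows from Theorem 3.2 and examples (i) and (iv). Constants below may depend on $k_0,c_1,C_1,\alpha_0$.

**Part (b).** Take $F_i^*=f_0(x_i)/\tau$ and $v_i(t)=-\log G\{(2Y_i-1)\tau t\}$. Then $v_i''\le\tau^2$, and (C1) holds with $h=1/\tau$ and $\gamma\asymp\tau^2$.

Given the covariates, the $\xi_i$ are independent, centered and sub-Gaussian with variance proxy one. For the logistic link they are bounded by $\tau$. For the probit link they equal $\mathbb E(\varepsilon_i\mid x_i,Y_i)$. With probability at least $1-2/D$, every column of $\Phi$ has inner product with $\xi$ at most $2\sqrt{\log D}$ in absolute value. This implies (C2).

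For $j\in J$, let $m_j$ be the first cut point that is at least $(n/L_\tau)^{1/(2\alpha_j+1)}$. Put $\bar m=L^2+\sum_{j\in J}m_j$. Then

$$L_\tau\bar m\asymp n\epsilon_n^2=o(\sqrt n).$$

Let $S$ consist of the null block and the blocks with $j\in J$ and $l\le m_j$. Let $\beta^*=\sqrt n\,\theta/\tau$ on these blocks, and let $f^\circ$ be the corresponding truncation of $f_0$.

By Hoeffding's inequality, with probability tending to one all entries of $\Phi^T\Phi$ are within $C\sqrt{L/n}$ of their expectations. Since $\bar m\sqrt{L/n}\to0$, the blocks in $S$ have $\|\Phi_j\|\lesssim1$. Therefore $\Lambda\asymp L\bar m$.

For $b$ in the cone of (C3),

$$\|b\|_1\le L^{-1/2}\|b\|_\lambda\le9(\Lambda/L)^{1/2}|b|\lesssim\bar m^{1/2}|b| .$$

It follows that $|\Phi b|^2\ge c_1|b|^2/2$ for large $n$. So (C3) holds with $\phi^2=c_1/2$.

By (B1) and (B2),

$$\mathbb E_0\sum_i(f^\circ-f_0)^2(x_i)\lesssim n\sum_jm_j^{-2\alpha_j}\le L_\tau\bar m,$$

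$$\|f^\circ-f_0\|_\infty\lesssim\sum_jm_j^{1/2-\alpha_j}\le\bar m\sqrt{L_\tau/n}\to0 .$$

Thus $\varrho=O_P(n\epsilon_n^2)=o_P(\sqrt n)$. Each row of $\Phi_j$ has norm at most $\sqrt{k_j/n}\le\lambda_j/\sqrt n$, so (C4) holds with probability tending to one. Multiplying the conclusion of Theorem 3.4 by $\tau^2/n$ proves (b).

**Part (c).** Let $\hat F_0$ be the value of $\hat F$ at $N=0$. The objective that defines it has gradient $O_P(1)$ at $\beta_0^*$. Its Hessian is at least a constant times $\tau^2I$ on a ball of radius of order $\sqrt n$. Hence

$$|\hat F_0-F^*|=O_P(\tau^{-2})=o_P(L^{3/2}).$$

Put $\hat\xi=-\nabla V(\hat F_0)$. The map $\nabla V$ is 1-Lipschitz and $\lambda_j\ge L^{3/2}\|\Phi_j\|$. By (C2), with probability tending to one, $|\Phi_j^T\hat\xi|\le\lambda_j/2$ for all $j$. Convexity then gives

$$P(N)\ge P(0)-\sum_{j\ge1}\frac{LN_j|\Phi_j^T\hat\xi|^2}{2\lambda_j^2}\ge P(0)-\frac{L|N|}8 .$$

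By (17),

$$\sum_{N\ne0}\frac{w_N}{w_0}\le D^{k_0/2}\{\exp(pe^{-7L/8})-1\}\to0 . \qquad∎$$

## References

Albert, J. H. and Chib, S. (1993). Bayesian analysis of binary and polychotomous response data. *J. Amer. Statist. Assoc.* 88.

Bai, R. (2020). Bayesian group regularization in generalized linear models with a continuous spike-and-slab prior. arXiv:2007.07021.

Boudou, A.-S., Caputo, P., Dai Pra, P. and Posta, G. (2006). Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22.

Bühlmann, P. and van de Geer, S. (2011). *Statistics for High-Dimensional Data.* Springer.

Castillo, I., Schmidt-Hieber, J. and van der Vaart, A. (2015). Bayesian linear regression with sparse priors. *Ann. Statist.* 43.

Göbel, A., Jenssen, M., Michelen, M., Pappik, M., Perkins, W. and Schiller, L. (2026). A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545.

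Grötschel, M., Lovász, L. and Schrijver, A. (1988). *Geometric Algorithms and Combinatorial Optimization.* Springer.

Jiang, W. (2007). Bayesian variable selection for high dimensional generalized linear models. *Ann. Statist.* 35.

Kondratiev, Y., Kuna, T. and Ohlerich, N. (2013). Spectral gap for Glauber type dynamics for a special class of potentials. *Electron. J. Probab.* 18.

Kumar, S., Sarkar, P., Tian, K. and Zhu, Y. (2026). High-magnetization sampling at low temperatures: Ising models and Bayesian sparse linear regression. arXiv:2609.08873.

Lovász, L. and Simonovits, M. (1993). Random walks in a convex body and an improved volume algorithm. *Random Structures Algorithms* 4.

McDonald, C. and Barron, A. R. (2024). Rapid Bayesian computation and estimation for neural networks via log-concave coupling. arXiv:2411.17667.

Meier, L., van de Geer, S. and Bühlmann, P. (2009). High-dimensional additive modeling. *Ann. Statist.* 37.

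Montanari, A. and Wu, Y. (2024). Provably efficient posterior sampling for sparse linear regression via measure decomposition. arXiv:2406.19550.

Polson, N. G. and Scott, J. G. (2012). Local shrinkage rules, Lévy processes and regularized regression. *J. R. Stat. Soc. B* 74.

Raskutti, G., Wainwright, M. J. and Yu, B. (2012). Minimax-optimal rates for sparse additive models over kernel classes via convex programming. *J. Mach. Learn. Res.* 13.

Ravikumar, P., Lafferty, J., Liu, H. and Wasserman, L. (2009). Sparse additive models. *J. R. Stat. Soc. B* 71.

Shin, M., Bhattacharya, A. and Johnson, V. E. (2016). Functional horseshoe priors for subspace shrinkage. arXiv:1606.05021.

Yang, Y., Wainwright, M. J. and Jordan, M. I. (2016). On the computational complexity of high-dimensional Bayesian variable selection. *Ann. Statist.* 44.

Zhang, Z. and Li, J. (2015). Compound Poisson processes, latent shrinkage priors and Bayesian nonconvex penalization. *Bayesian Anal.* 10.
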